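\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{notat}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\KK}{\mathbb K}\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}\newcommand{\V}{\mathcal V}\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}\newcommand{\PP}{\mathfrak P}
\newcommand{\End}{\operatorname{End}}\newcommand{\Gal}{\operatorname{Gal}}

\title{Toric points of smooth projective families}
\author{Claude}
\date{Autonomous unpublished manuscript}
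\begin{document}
\maketitle

\begin{abstract}
We prove the Andr\'e--Oort conjecture for arbitrary smooth projective families over number fields, with complex multiplication understood in the sense of Galois representations: the Zariski closure of any set of points whose connected $\ell$-adic monodromy groups are all tori is of Shimura type. We also show that such points of bounded degree lie in finitely many fibres of the period map. The proof counts canonical lifts, with a bound polynomial in $p$, at a small split prime supplied by the recent zero-free half-plane for Dedekind zeta functions.
\end{abstract}

\section{Introduction}
Let $f\colon Y\to X$ be a smooth projective morphism of varieties over a number field $k\subset\Qb\subset\C$, and fix $w\ge0$. Each $x\in X(\Qb)$ gives a Hodge structure $H^w(Y_x(\C),\Q)$ and Galois representations $H^w_{\text{\'et}}(Y_x,\Q_\ell)$. We call $x$ \emph{toric} if, for every $\ell$, the identity component of the Zariski closure of the image of Galois is a torus. This is the Galois-theoretic meaning of complex multiplication. The Mumford--Tate conjecture predicts that it agrees with the Hodge-theoretic one.

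On an irreducible subvariety $Z\subseteq X_\C$, the local period map takes values in an orbit $\check D_Z$ of the connected algebraic monodromy group of $Z$ on a flag variety. We say that $Z$ is of \emph{Shimura type} if the image has the same dimension as $\check D_Z$. The period map then sends $Z$ dominantly to a connected Shimura variety, possibly a point. Klingler's Andr\'e--Oort conjecture for variations of Hodge structure \cite{Kli} predicts that points with complex multiplication can be dense only in such $Z$.

For families of abelian varieties the two notions of complex multiplication agree, by Faltings, and the prediction is a theorem of Tsimerman \cite{Tsi}. Pila--Shankar--Tsimerman \cite{PST} treat special points of all Shimura varieties, and Orr--Skorobogatov \cite{OS} prove finiteness of CM abelian varieties and K3 surfaces over fields of bounded degree. For general families the toric locus, defined there using one fixed $\ell$, has been studied by Cadoret--Stix \cite{CS}. Sparsity of its points of bounded degree is part of a conjecture of Cadoret \cite{Cad}, known over curves by Cadoret--Tamagawa \cite{CT}. The usual methods do not apply: a general family has no Hecke correspondences, and we have no control of the complex periods of a toric point.

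We prove the following, with no hypothesis on the base, the monodromy or the Hodge numbers.

\begin{theorem}\label{t:main}
Every irreducible component of the Zariski closure of a set of toric points is of Shimura type.
\end{theorem}

\begin{theorem}\label{t:bounded}
For every $d$, the period map is constant on each irreducible component of the Zariski closure of the toric points of degree at most $d$.
\end{theorem}

\begin{cor}\label{c:hyp}
Consider smooth hypersurfaces of dimension $n\ge1$ and degree $m\ge3$, with $w=n$.
\begin{enumerate}[i)]
\item If $(n,m)\ne(2,3)$, the toric ones defined over number fields of bounded degree form finitely many $\Qb$-isomorphism classes.
\item If $n\ge2$ and $m\ge\max(5,n+2)$, the toric ones are not Zariski dense in the parameter space.
\end{enumerate}
\end{cor}

Our analytic input comes from recent preprints extending the work of OpenAI \cite{OAI}. Any fixed constant smaller than $1$ would serve.

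\begin{theorem}[{Cureton--Thorner \cite[Thm.\ 1.1]{CuT}; see also Liu \cite{Liu}}]\label{t:zero}
The Dedekind zeta function of a number field has no zero with real part greater than $31/32$.
\end{theorem}

As in the work of Edixhoven \cite{Edi} and Klingler--Yafaev \cite{KY}, we play a large Galois orbit against a small split prime. Suppose that the period fibre through a toric point has degree $d$. We find a prime $p$, at most a power of $\log d$, at which all its conjugates are canonical lifts in the sense of Serre--Tate. On the other hand, away from a fixed Hodge locus there are at most $p^c$ canonical lifts, with $c$ independent of $p$. Together these bound $d$.

The count of canonical lifts is the main new step. It uses degree estimates on $p$-jet spaces in the manner of Buium \cite{Bui}, and it is a uniform counterpart of Moonen's results on canonical lifts in Shimura varieties \cite{Moo}. Like Lawrence--Venkatesh \cite{LV}, we transfer functional transcendence from complex to $p$-adic period maps. Remark \ref{r:end} describes what the method leaves open.

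\section{Period mappings}\label{s:period}
To prove either theorem we may replace $X$ by the component in question, so that the given toric points are dense. We may also enlarge $k$, shrink $X$ and pass to finite \'etale covers. This allows the following assumptions.

\begin{notat}
\begin{itemize}
\item $X$ is smooth and geometrically connected. The monodromy group of $H=R^wf_*\Z/\text{torsion}$ is trivial modulo $3$ and has connected Zariski closure.
\item $X$ is the complement of a strict normal crossings divisor in a smooth projective variety $\bar X$, over which a modification of $Y\times_XY$ extends to a semistable family \cite{ALT}.
\item $\g\subseteq\End(H_\Q)$ is the monodromy Lie algebra. It is semisimple, and is a variation of Hodge structure of weight zero.
\end{itemize}
\end{notat}

Following Blasius \cite{Bla}, call a Hodge class at a $\Qb$-point \emph{de Rham} if its de Rham component is defined over $\Qb$ and corresponds to its $p$-adic component under the comparison isomorphism, for all $p$ and all embeddings $\Qb\to\Qb_p$. Varying the embedding shows that its $p$-adic components are all Galois invariant over any field of definition of the de Rham component. An ideal $V\subseteq\g$ is \emph{admissible} if the orthogonal projector $\End(H_\Q)\to V$ is de Rham.

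Fix an admissible $V$. It has \'etale realisations $T_\ell=(V\cap\End H)\otimes\Z_\ell$ and a de Rham realisation over $k$, whose canonical extension to $\bar X$ we denote by $(\V,\nabla,F^\bullet)$. Let $X'\subseteq\bar X$ be the complement of those boundary divisors around which $V$ has non-trivial monodromy. By Griffiths, the period map of $V$ extends to a proper map on $X'$. Its Stein factorisation
\[\pi\colon X'\longrightarrow B\]
is algebraic \cite{BBT}. Thus $B$ is normal, $\pi$ is proper with connected fibres, and $V$ descends to $B$, where it has finite period map. The fibres of $\pi$ are the maximal connected subvarieties on which $V$ is trivial. Hence $\pi$ is defined over $k$ and the $T_\ell$ descend to $B$ (see \cite[\S1.4]{BST}).

For subvarieties $Z\subseteq B$, monodromy and Shimura type will refer to $V$. Write $\h_Z\subseteq V$ for the monodromy algebra of $Z$, and $\xi_Z\in\End V$ for the projector onto it which is orthogonal for the Killing form. We regard $\xi_Z$ as a flat Hodge class on a smooth subvariety of $X'$ dominating $Z$.

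\begin{lemma}\label{l:dR}
A flat Hodge class on a connected $\Qb$-variety over $X'$ which is de Rham at one point is de Rham at all $\Qb$-points. If $Z$ is defined over $\Qb$, then $\xi_Z$ is de Rham.
\end{lemma}
\begin{proof}
The local system $T_p$ is de Rham on all of $X'$ \cite{LZ}, with associated bundle $\V$. For such local systems on smooth varieties there is a comparison between \'etale and de Rham cohomology, compatible with tensor products and pullback \cite[Thm.\ 1.1]{DLLZ}. In degree zero, it shows that the comparison at any point matches the global flat tensors in the two realisations. Applied to resolutions of irreducible components, this gives the first claim. The second follows because the monodromy group is reductive, and so is the stabiliser of the global flat tensors.
\end{proof}

The same argument for $H$ on $X$ shows that $\g$ is admissible. Call $V$ \emph{minimal} if no $\h_Z$ is a non-zero proper ideal of $V$. A general specialisation of $Z$ has the same monodromy, so it is enough to test $Z$ defined over $\Qb$. If $\h_Z$ is an ideal, then it and its complement are admissible by Lemma \ref{l:dR}. By induction, $\g$ is a direct sum of minimal admissible ideals.

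Let $\Sigma\subseteq B$ be the Zariski closure of the union of all positive-dimensional subvarieties of Shimura type. It is defined over $k$, since the algebraic monodromy group of a regular connection is its differential Galois group. Let $\E$ be the total space of $\End\V$ over $X'$.

\begin{lemma}\label{l:locus}
Suppose that $V$ is minimal and $B$ is not of Shimura type. After enlarging $k$, there is a closed $k$-subvariety $\Lambda\subseteq F^0\E$, finite over $X'$, such that:
\begin{enumerate}[i)]
\item the $\Qb$-points of $\Lambda$ are de Rham Hodge classes;
\item near each of its points, $\Lambda$ is the reduced intersection of $F^0\E$ with the leaf of $\nabla$ through that point;
\item the image $\Delta$ of $\Lambda$ in $X'$ is a union of fibres of $\pi$, and $\pi^{-1}(\Sigma)\subseteq\Delta\ne X'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ be a component of $\Sigma$. We claim that $\h_Z$ is not an ideal. It is non-zero, so otherwise $\h_Z=V$, and then $Z$ is not of Shimura type. Subvarieties $Z'\subseteq Z$ of Shimura type are therefore weakly special and atypical, meaning that
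\[\dim\check D_{Z'}-\dim Z'<\dim\check D_Z-\dim Z.\]
The maximal atypical weakly special subvarieties of $Z$ form finitely many algebraic families \cite[Thm.\ 7.1, Lem.\ 7.5]{BU} (see also \cite{BKU,RU}). One family with positive-dimensional members must sweep out a dense subset of $Z$, so it has a Hodge generic member. The monodromy algebra of this member is an ideal \cite{And}. It is non-zero and proper, contrary to minimality.

Let $\Lambda_Z$ be the connected component of the locus of Hodge classes which contains $\xi_Z$. It satisfies ii) by definition, and it is algebraic and finite over $X'$ \cite{CDK}. It is the largest connected subvariety of $F^0\E$ which contains $\xi_Z$ and is tangent to the leaves. As in \cite{Voi}, it is therefore defined over $\Qb$, and Lemma \ref{l:dR} gives i).

Since $V$ is constant on the connected fibres of $\pi$, the image of $\Lambda_Z$ is a union of fibres, and so contains $\pi^{-1}(Z)$. If the image were $X'$, then $\xi_Z$ would have finite monodromy orbit and $\h_Z$ would be an ideal. Take $\Lambda=\bigcup_Z\Lambda_Z$.
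\end{proof}

Let $\kappa\supseteq k$ be algebraically closed and $x\in X'(\kappa)$. A \emph{graded frame} at $x$ is a basis $\epsilon$ of $\V$ over $\hat\OO_{X',x}$, with a degree assigned to each vector, such that $F^j$ is spanned by the vectors of degree at least $j$ and
\[\nabla\epsilon=\epsilon\,d\tau\]
for a matrix $\tau$ of degree $-1$ vanishing at $x$. Write $\epsilon=\epsilon_0u$, with $\epsilon_0$ flat and $u(x)=1$. Then $du=u\,d\tau$, so $u-1$ has negative degree. Thus $u$ is the period map, written in a big cell of the flag variety, and $\tau$ is its component of degree $-1$. In particular, the frame is determined by its value at $x$.

\begin{lemma}\label{l:tau}
Let $b=\pi(x)$.
\begin{enumerate}[i)]
\item The entries of $\tau$ lie in the subring $\hat\OO_{B,b}\subseteq\hat\OO_{X',x}$ and generate an ideal of finite colength there.
\item If the image under $\tau$ of the formal germ of $B$ at $b$ contains the germ of a line through $0$, then $b\in\Sigma$.
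\end{enumerate}
\end{lemma}
\begin{proof}
The inclusion of rings is Zariski's subspace theorem, as $B$ is normal. The data are defined over a finitely generated field, so we may assume $\kappa=\C$. Then $u$ is holomorphic near $b$ and has finite fibres. Along a curve on which $\tau$ is constant, so is $u$. This proves i).

In ii), there is an analytic curve through $b$ on which $\tau=\lambda v$, for a fixed nilpotent matrix $v\ne0$ and a non-constant function $\lambda$. On it, $u=\exp(\lambda v)$ lies in an algebraic curve $\Gamma$. Let $Z\subseteq B$ be the Zariski closure of the analytic curve. By the Ax--Schanuel theorem \cite[Thm.\ 1.1]{BT}, a component of the intersection of $Z\times\Gamma$ with the graph of the period map has the expected dimension if its projection is Zariski dense in $Z$. Hence $1\le\dim Z+1-\dim\check D_Z$, and $Z$ is of Shimura type.
\end{proof}

\section{Canonical coordinates}\label{s:coords}
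Spread out all the above over some $\OO_k[1/N]$, so that $B$ is normal and $\pi_*\OO=\OO$. From now on $p$ is a large prime, completely split in $k$. Constants may depend on the family and on $V$, but never on $p$.

\begin{notat}
\begin{itemize}
\item Put $\F=\overline\F_p$, $W=W(\F)$, $K=W[1/p]$ and $T=T_p$. Let $\sigma$ be the Frobenius of $W$.
\item Let $\OO$ be the valuation ring of $\bar K$, and fix an embedding $\Qb\to\bar K$.
\item The distance between two $\OO$-points is the least $|a|$ such that they agree modulo $a$. We write $\Delta(\OO)$ for $\Delta(\bar K)\cap X'(\OO)$.
\end{itemize}
\end{notat}

We recall two standard facts.

\smallskip\noindent\textbf{(A)} The twist $V(-w)$ is a summand of the cohomology of our semistable family, cut out by a de Rham projector which is integral at large $p$. By \cite[Thms.\ 2.6, 6.2]{Fal}, $\V(-w)$ is a logarithmic Fontaine--Laffaille module on $\bar X$, with weights in $[0,2w]$, associated with $T(-w)$. In particular, for $y\in X'(\OO)$ the representation $T_y[1/p]$ is crystalline. Its filtered isocrystal is the space of flat sections of $\V$ on the residue disk, with the Hodge filtration at $y$.

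\smallskip\noindent\textbf{(B)} A point $a\in X'(\F)$ is \emph{ordinary} if its Newton and Hodge polygons agree. Over the formal ordinary locus, $\V$ has an increasing slope filtration $U_\bullet$ opposite to $F^\bullet$. Up to twist, $U_j/U_{j-2}$ is the Dieudonn\'e module of an ordinary $p$-divisible group, whose Tate module is dual to the corresponding subquotient of $T$ \cite[Thm.\ 7.1]{Fal}. Let $\G$ be the product of these groups, and let $q$ be the tuple of their Serre--Tate parameters in $\hat\OO_{X',a}$. The extension classes between adjacent graded pieces of $T_y$ are the Kummer classes of $q(y)$. Moreover, the modules $F^j\cap U_j$ have bases over $\hat\OO_{X',a}$ in which $\nabla$ has a matrix of degree $-1$ with entries $d\log q$ \cite[\S\S1.3--1.4]{Del}.

\smallskip
Call a point $y$ of $X'(\OO)$ or $B(\OO)$ \emph{canonical} if $T_y$ becomes a direct sum of modules $\Z_p(j)$ on an open subgroup of $\Gal(\bar K/K)$. A canonical $y\in X'(\OO)$ has ordinary reduction, and $F^j_y$ is the sum of the parts of slope at least $j$. Also $q(y)=1$, because the Kummer map is injective on principal units.

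We obtain uniformity in $p$ by passing to limits. Suppose that $p_r\to\infty$ and $0<\delta_r\le|p_r|$, and fix a non-principal ultrafilter, to which ``almost all $r$'' refers. In the ultraproduct of the fields $\bar K$, the sequences with $|a_r|\le\delta_r^{-m}$ for some $m$ form a valuation ring. Its residue field $\KK$ is the \emph{limit at scale $\delta_r$}. It is algebraically closed, and it is complete for the valuation $\lim\log|a_r|/\log\delta_r$, which is trivial on $\Qb$.

Power series with integral coefficients have coefficientwise limits, and these commute with evaluation at points of positive valuation. The valuation ring above contains a copy of $\KK$ over $\Qb$, which gives:

\smallskip\noindent\textbf{(C)} If the limit of points $y_r\in X'(\OO)$ lies on $\Delta$, then for almost all $r$ the point $y_r$ is within $\delta_r^2$ of a point of $\Delta(\OO)$.

\begin{prop}\label{p:finite}
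There are integers $\nu,e$ such that the following hold for all large $p$.
\begin{enumerate}[i)]
\item If $a\in X'(\F)$ is ordinary, then so is every point of its fibre, and the Serre--Tate parameters at these points are pulled back from a single tuple $q$ in $R=\hat\OO_{B,\pi(a)}$.
\item The ring $R$ is generated by $\nu$ elements as a $W[[q-1]]$-module.
\item At most $\nu$ canonical points of $B(\OO)$ have a given reduction. Each lifts to $X'(A)$, where $A=W[\varpi]$ and $\varpi^e=p$.
\end{enumerate}
\end{prop}
\begin{proof}
i) Enlarging $N$, stratify $B$ by smooth $\OO_k[1/N]$-schemes $S$ such that $\pi^{-1}(S)_{\rm red}\to S$ is flat with geometrically reduced fibres. Lift $\pi(a)$ to a $W$-point $b_0$ of its stratum, and let $P$ be the fibre over $b_0$. It is proper and flat over $W$, and its special fibre $P_0$ is the reduced, connected fibre through $a$. On $P_K$, the local system $T$ is pulled back from $b_0$. Every closed point of $P_0$ lifts to $P(\OO)$, so by (A) all of them are ordinary.

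The \'etale parts of $\G$ and of its dual give local systems on $P_0$, and hence on $P$. On $P_{\bar K}$ they are built from subquotients of $T$, so they are trivial. The specialisation map $\pi_1(P_{\bar K})\to\pi_1(P_0)$ is surjective, so they are trivial on $P_0$. Choose bases accordingly. At every point of $P(\OO)$ the Serre--Tate parameters are then the Kummer classes of the one representation $T_{b_0}$. They are therefore constant on $P$, and $\G$ splits over each completed local ring of $P_0$.

In a local ring of $P_0$, an element has at most one $p^n$th root, and it has one if it does in the completion. So $\G$ splits over $P_0$. On the formal completion of $X'$ along $P_0$, it is thus a deformation of a split group, and its Serre--Tate parameters are global functions. By the theorem on formal functions, they lie in $R$.

ii) By Nakayama's lemma, it suffices to bound the length of $R/(p,q-1)$. Suppose that this length tends to infinity along ordinary points $a_r$, with $p_r\to\infty$. The ultraproduct $\kappa$ of the residue fields has characteristic zero. The reductions of the bases in (B) have as their limit a graded frame over $\kappa$, with $\tau=\log q$. By Lemma \ref{l:tau} i), we have $\m^n\subseteq(q-1)+\m^{n+1}$ in the limiting local ring of $B$, for some $n$. This condition involves only finitely many coefficients, so it holds in $R/p$ for almost all $r$. It bounds the length, a contradiction.

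iii) Canonical points are zeros of $q-1$. So there are at most $\nu$ with a given reduction, each of degree at most $\nu$ over $K$. Every fibre of $\pi$ has a point of bounded degree, which is integral by properness. Finally, an extension of $K$ of degree $n<p$ is $K(p^{1/n})$.
\end{proof}

We extend $\sigma$ to an isometric automorphism of $\bar K$ fixing $\varpi$.

\section{Split primes}
In this section $C$ denotes a constant which may increase from line to line. By the explicit formula, Theorem \ref{t:zero} has the following consequence. If $E/\Q$ is Galois of bounded degree and absolute discriminant $D_E$, then
\begin{equation}\label{e:split}
\#\{p\le y: p\text{ splits completely in }E\}\ge y^{3/4}\qquad\text{for }y\ge C(\log3D_E)^C.
\end{equation}

\begin{prop}\label{p:primes}
Let $x\in X(\Qb)$ be toric, $b=\pi(x)$ and $d=[k(b):\Q]$. If $y\ge C(\log3d)^C$, then for at least $y^{1/2}$ primes $p\le y$, completely split in $k$, every conjugate of $b$ over $k$ is a canonical point of $B(\OO)$.
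\end{prop}
\begin{proof}
\emph{Hecke characters.} Fix embeddings $\Qb\to\Qb_\ell$. Over a finite extension of $k(x)$, the representation $H_x\otimes\Qb_2$ is a sum of Hodge--Tate characters, hence of algebraic Hecke characters \cite[Ch.\ III]{Ser}. Frobenius polynomials are rational and independent of $\ell$, and all the representations are semisimple. So the same characters give $H_x\otimes\Qb_\ell$ for every $\ell$, and they are permuted by $\Gal(\Qb/\Q)$. View their infinity types as functions $\Gal(\Qb/\Q)\to\Z$. They are bounded by $w$, and form a set of bounded size stable under left translation. They therefore factor through a quotient of bounded order.

It follows that $V_b\otimes\Qb_\ell=\bigoplus_nV_{\ell,n}$, where an open subgroup acts on $V_{\ell,n}$ by a Hecke character of type $n$, a difference of two of these types. Consider the boundedly many $n$ which occur for some $\ell$. Let $E$ be the smallest Galois number field containing $k$ such that they all factor through $\Gal(E/\Q)$. It has bounded degree. The absolute Galois group of $L=E\cdot k(b)$ preserves each $V_{\ell,n}$.

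For an ideal or element $\mathfrak a$ of $E$, put $n(\mathfrak a)=\prod_{\gamma\in\Gal(E/\Q)}\gamma(\mathfrak a)^{n(\gamma)}$. Call an algebraic number \emph{unitary} if all its archimedean absolute values are $1$. For almost all primes $\PP$ of $L$, each eigenvalue $\alpha$ of Frobenius on $V_{\ell,n}$ is unitary and generates $n(N_{L/E}\PP)$. Moreover, $\alpha$ has bounded degree. Indeed, $\pi^{-1}(b)\cap X$ has a point $x'$ of bounded degree over $k(b)$, and a bounded power of $\alpha$ is a ratio of Frobenius eigenvalues on $H_{x'}$.

Let $J$ be the group of fractional ideals $\mathfrak a$ of $E$ such that every $n(\mathfrak a)^{c_1}$ has a unitary generator in $E$. Taking norms of the $\alpha$ shows that, for a suitable constant $c_1$, it contains almost all $N_{L/E}\PP$. It also contains the principal ideals. By class field theory, its index is at most $[L:E]\le d$.

\emph{The discriminant.} We use small generators, as in \cite{EV}. By \eqref{e:split}, more than $d$ primes below $y_0=C(d\log3D_E)^C$ split completely in $E$. So $\mathfrak p/\mathfrak p'\in J$ for prime ideals above two distinct such primes. Let $\beta_n$ be a unitary generator of $n(\mathfrak p/\mathfrak p')^{c_1}$. Its multiple by some positive integer at most $y_0^C$ is integral. An element of $\Gal(E/\Q)$ which fixes $\beta_n$ fixes $n(\mathfrak p)$, and hence fixes $n$ under left translation. So $E$ is generated by the conjugates of $k$ and of the $\beta_n$. This gives $D_E\le Cy_0^C$, whence
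\begin{equation}\label{e:disc}
\log D_E\le C\log3d.
\end{equation}

\emph{The lattice.} Let $p$ split completely in $E$. Each $V_{p,n}$ is then defined over $\Q_p$, and at every place above $p$ an open subgroup of inertia acts on it by a power of the cyclotomic character. We need $T_b=\bigoplus_n(T_b\cap V_{p,n})$. This holds unless the reductions of some $V_{p,n}$ and $V_{p,n'}$, with $n\ne n'$, share a Jordan--H\"older factor as representations of $\Gal(\Qb/L)$.

Fix $n\neq n'$ and a finite set of such primes, with product $M$. For $\mathfrak a\in J$, let $\psi(\mathfrak a)$ be the $c_2$th power of a unitary generator of $(n-n')(\mathfrak a)^{c_1}$. A unitary unit is a root of unity, and all degrees are bounded. So for a suitable constant $c_2$, the map $\psi$ is a well-defined homomorphism, and $\psi(N_{L/E}\PP)=(\alpha/\alpha')^{c_1c_2}$ for any eigenvalues $\alpha,\alpha'$ on the two summands.

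Reducing $\psi$ gives a homomorphism from the ideals in $J$ prime to $M$ to $\prod_{p\mid M}\F_p^\times$. It kills the ray modulo $M$, and it kills almost all $N_{L/E}\PP$ because of the shared factors. Its image therefore has order at most $d$. Evaluating on principal ideals shows that the image contains all $c_3$th powers, for a constant $c_3$. Thus $\prod_{p\mid M}\bigl((p-1)/c_3\bigr)\le d$, and at most $C\log3d$ primes are excluded.

\emph{Integrality.} A conjugate of $x$ extends to $\bar X(\OO)$. Suppose it meets boundary divisors with multiplicities $m_i>0$ and monodromy logarithms $N_i\in\End V$. For large $p$, Abhyankar's lemma shows that an open subgroup of inertia acts unipotently on $V\otimes\Q_2$, with logarithm $\sum m_iN_i$. This sum vanishes because the point is toric. All elements of the open monodromy cone have the same weight filtration \cite{CK}, so each $N_i$ vanishes. Hence the point lies in $X'(\OO)$.

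The proposition now follows from \eqref{e:split} and \eqref{e:disc}.
\end{proof}

\section{Reduction steps}

\begin{proof}[Proof of Theorem \ref{t:bounded}]
Take $V=\g$. By Proposition \ref{p:primes}, the image $b$ of a toric point of bounded degree is canonical at one of a fixed finite set of large primes. Its reduction lies over a fixed finite field. By Proposition \ref{p:finite} iii), there are finitely many such $b$. They are dense in $B$, so $B$ is a point. Thus $\g=0$, and the period map of $H$ is constant.
\end{proof}

Theorem \ref{t:main} rests on a count in which the residue field is unrestricted.

\begin{prop}\label{p:count}
Suppose that $V$ is minimal and $B$ is not of Shimura type. There is a constant $c$ such that, for all large $p$, at most $p^c$ canonical points of $B(\OO)$ lie outside $\pi(\Delta)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}, assuming Proposition \ref{p:count}]
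Write $\g=\bigoplus V_i$ with each $V_i$ minimal. Let $V$ be one of them, and suppose that $B$ is not of Shimura type. Let $b\notin\pi(\Delta)$ be the image of a toric point, and let $d$ be its degree. By Proposition \ref{p:primes}, all its conjugates over $k$ are canonical at some large $p\le C(\log3d)^C$. Proposition \ref{p:count} gives $d\le[k:\Q]\,p^c$. Hence $d$ and $p$ are bounded, and there are finitely many such $b$. This contradicts the density of the toric points. So $X$ is of Shimura type for each $V_i$, which finishes the proof if $\g$ is $\Q$-simple.

In general, Griffiths transversality now shows that each $V_i$ has Hodge types $(-1,1)$, $(0,0)$, $(1,-1)$. Its period map is a dominant morphism $X\to S_i$ to a connected Shimura variety of neat level, for the adjoint group with Lie algebra $V_i$. There are only finitely many such morphisms \cite{Tsu}, so after enlarging $k$ this one is defined over $k$. The pullback of the canonical adjoint $p$-adic local system is $V_i\otimes\Q_p$. Indeed, both extend the same geometric representation, whose image has trivial centraliser among the Lie algebra automorphisms of $V_i\otimes\Q_p$.

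We claim that the image $s\in S_i$ of a toric point is special. We use two results from \cite{BST} (see Thm.\ 1.5 and the discussion before it), valid for large $p$. The canonical local system comes from a Fontaine--Laffaille module whose Kodaira--Spencer map is injective at every point, and every ordinary point lifts to a special point over $W$. Thus (B) applies on $S_i$, where $q$ is a closed immersion on each residue disk.

By Proposition \ref{p:primes}, $s$ is canonical at arbitrarily large $p$, and there $q(s)=1$. Let $s'$ be a special $W$-point with the same reduction. Its Galois representation is toric, so $q(s')$ consists of roots of unity in $1+pW$. Hence $q(s')=1$ and $s=s'$.

Special points are therefore dense in the image of $X$ in $\prod S_i$. By the Andr\'e--Oort theorem \cite{PST}, the closure of this image is a special subvariety. Its monodromy algebra is $\bigoplus V_i$, so it is the whole product.
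\end{proof}

\begin{proof}[Proof of Corollary \ref{c:hyp}]
In i), Griffiths' infinitesimal Torelli theorem shows that an irreducible family with constant periods lies in one projective equivalence class. Apply Theorem \ref{t:bounded}. In ii), $\g$ is the full symplectic or orthogonal algebra of the primitive cohomology. It has a Hodge component of type $(j,-j)$ with $j\ge2$, so the parameter space is not of Shimura type.
\end{proof}

\section{Local argument}
We prove Proposition \ref{p:count} in three steps. Too many canonical points produce an arc which is nearly compatible with Frobenius. Such an arc must start close to $\Delta$. Finally, a canonical point close to $\Delta$ lies on it.

\begin{lemma}\label{l:arc}
For each $r\ge1$ there is $c(r)$ with the following property, for $p$ large in terms of $r$. Any set of more than $p^{c(r)}$ canonical points of $B(\OO)$ contains $\pi(t(0))$ for some $t\in X'(A[[s]])$ such that $Q=q\circ t$ satisfies
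\begin{equation}\label{e:arc}
Q\not\equiv1\pmod\varpi,\qquad Q^\sigma(s^p)\equiv Q(s)^p\pmod{p^r}.
\end{equation}
\end{lemma}
\begin{proof}
Twist $\V$ so that its weights lie in $[0,2w]$, and put $r'=r+2w$. Implied constants may depend on $r$. Cover $X'$ by finitely many affine opens $\mathcal U=\bar X\setminus D$, with $D$ very ample, each carrying \'etale coordinates $z_i$ and a basis of $\V$ adapted to $F^\bullet$. Let $\Phi$ be the Frobenius lift $z_i\mapsto z_i^p$, and $\varphi\colon\Phi^*\V\to\V$ the Frobenius map.

We first show that the entries of $\varphi$ modulo $p^{r'}$ are polynomials of degree $O(p)$. Near the generic point of a component of $D_\F$, choose logarithmic coordinates $z'$ on $\bar X$, independently of $p$, with associated lift $\Phi'$. By (A), the Frobenius map for $\Phi'$ is regular there. Newton's method shows that $\Phi(z')$ modulo $p^{r'}$ has poles of order $O(p)$ along $D$. The two Frobenius maps differ by the Taylor series of $\nabla$ evaluated at $\Phi(z')-\Phi'(z')$. This difference is divisible by $p$, so only boundedly many terms survive modulo $p^{r'}$. Hence $\varphi$ has poles of order $O(p)$ along $D$, as required.

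Now consider pairs $(y,y_0)\in\mathcal U(A/p^{r'})\times\mathcal U(W/p^{r'})$ such that:
\begin{itemize}
\item $y$ and $y_0$ have the same reduction, and the $z_i(y_0)$ are Teichm\"uller elements;
\item the filtration $F^\bullet_y$, transported to $\V_{y_0}\otimes A$, is stable under $\varphi\otimes\sigma$.
\end{itemize}
Transport modulo $p^{r'}$ is given by a Taylor polynomial of bounded degree. So in Witt coordinates these pairs form an affine $\F$-variety $\mathcal C$, defined by equations of degree $p^{O(1)}$ in boundedly many variables. By B\'ezout's inequality, $\mathcal C$ has $p^{O(1)}$ irreducible components.

By Proposition \ref{p:finite} iii), each of our canonical points lifts to some $\mathcal U(A)$, and so gives a point of some $\mathcal C$. If $c(r)$ is large, two points with distinct reductions in $B$ lie on the same component. Join them by an irreducible curve. A branch at the first point gives an $\F[[s]]$-point of $\mathcal C$ with non-constant image in $B$. Replace $s$ by $s^{p^{r'}}$. The Witt vectors involved then lie in $W[[s]]/p^{r'}$, where $s$ is identified with its Teichm\"uller lift. By smoothness, the resulting point lifts to $t\in\mathcal U(A[[s]])$, with $t(0)$ our first canonical point. Proposition \ref{p:finite} ii) gives $Q\not\equiv1\pmod\varpi$.

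Let $\Omega$ be an algebraic closure of $\F((s))$, and view $t$ as a point over $W(\Omega)[\varpi]$. Its reduction is ordinary, and its Serre--Tate parameters are $Q/[\bar Q]$, where $\bar Q=Q\bmod\varpi$. Let $\lambda$ be their logarithm. In bases of $U_j/U_{j-2}$ with $\varphi\epsilon=p^j\epsilon$ and $\varphi\epsilon'=p^{j-1}\epsilon'$, the Hodge filtration is spanned by $\epsilon+\epsilon'\lambda$. The equations of $\mathcal C$ give
\[p^{j-1}(\sigma\lambda-p\lambda)\equiv0\pmod{p^{r'}}.\]
Hence $\lambda\equiv0$ and $Q\equiv[\bar Q]$ modulo $p^r$. Since $\sigma[\bar Q]=[\bar Q]^p$, this proves \eqref{e:arc}.
\end{proof}

The next lemma uses the principle that a germ stable under a contracting Frobenius is a cone; compare \cite{Moo,EK}.

\begin{lemma}\label{l:cone}
There is an $r$ such that, for all large $p$, if $t\in X'(A[[s]])$ has $t(0)$ canonical and satisfies \eqref{e:arc}, then $t(0)$ is within $|p|$ of a point of $\Delta(\OO)$.
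\end{lemma}
\begin{proof}
Otherwise there are counterexamples for every $r$, with $p_r\to\infty$. First fix one, and put $b=\pi(t(0))$. Since $Q(0)=1$ and $Q\not\equiv1\pmod\varpi$, there is $a_0\in\OO$ with $|a_0|<1$ such that
\[|Q(a_0)-1|=\sup_{|s|\le|a_0|}|Q(s)-1|=|p|.\]
Put $v=\log Q(a_0)$, $a_{j+1}=\sigma^{-1}(a_j)^p$ and $b_j=\pi(t(a_j))$. For $j+1<r$, induction using \eqref{e:arc} gives
\begin{equation}\label{e:orbit}
\sup_{|s|\le|a_j|}|Q(s)-1|=|p|^{j+1},\qquad\log q(b_j)\equiv p^j\sigma^{-j}(v)\pmod{p^r}.
\end{equation}

We claim that $b_j$ is within $|p|^{(j+1)/\nu}$ of $b$. Let $z$ be an affine coordinate on $B$ centred at $b$. By Proposition \ref{p:finite} ii), it satisfies a monic equation of degree $\nu$ over $A[[q-1]]$. Let $g$ be the monic polynomial obtained by setting $q=1$, so that $|g(z(t(s)))|\le|Q(s)-1|$. The series $z\circ t$ maps the disk $|s|\le|a_j|$ onto a disk about $0$, say of radius $\rho$. The supremum of $|g|$ there is at least $\rho^\nu$. So $\rho^\nu\le|p|^{j+1}$, proving the claim.

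Now pass to the limit $\KK$ at scale $|p_r|$, keeping the same letters. We obtain an element $p$ with $0<|p|<1$, an isometric automorphism $\sigma$ fixing it, and a point $x=\lim t(0)$ above $b$. The bases in (B) give a graded frame at $x$, whose matrix $\tau=\log q$ converges near $b$. By the claim and \eqref{e:orbit},
\[b_j\longrightarrow b,\qquad\tau(b_j)=v_j:=p^j\sigma^{-j}(v)\ne0\quad\text{for all }j\ge0.\]

Let $I$ be the ideal of convergent power series over $\KK$ which vanish at $v_j$ for all large $j$. It contains the ideal of the image under $\tau$ of the germ of $B$ at $b$. The semilinear bijection $\Theta$ defined by $(\Theta g)(u)=g^\sigma(pu)$ satisfies $(\Theta g)(v_j)=\sigma(g(v_{j+1}))$. Hence $\Theta I=I$. On forms of degree $n$, it multiplies the Gauss norm by $|p|^n$.

This forces $I$ to be homogeneous. To see this, work modulo a power of the maximal ideal $\m$, and let $\bar I$ be the image of $I$. The space $(\bar I\cap\m^n)/(\bar I\cap\m^{n+1})$ is the graph of a linear map $h$ from a space of forms of degree $n$ to $\m^{n+1}/(\bar I\cap\m^{n+1})$. Since $h=\Theta h\Theta^{-1}$, we have $\|h\|\le|p|\,\|h\|$, so $h=0$. Thus $\bar I$ contains the leading form of each of its elements, and is graded. By Krull's intersection theorem, $I$ is generated by finitely many forms.

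These forms vanish at $v_j$ for large $j$, hence on the line through it. As $\tau$ is finite, its formal and analytic image germs agree. Lemma \ref{l:tau} ii) gives $b\in\Sigma$, so $x\in\Delta$. By (C), almost all the points $t(0)$ are within $|p_r|^2$ of $\Delta(\OO)$, a contradiction.
\end{proof}

The last step is a gap principle of the kind introduced by Tate--Voloch \cite{TV}.

\begin{lemma}\label{l:gap}
For all large $p$, a canonical point of $X'(\OO)$ within $|p|$ of a point of $\Delta(\OO)$ lies on $\Delta$.
\end{lemma}
\begin{proof}
Suppose that $x_r$ are counterexamples, with $p_r\to\infty$. Each has positive distance from $\Delta(\OO)$. So we may choose $y_r\in\Delta(\OO)$, at distance $\delta_r\le|p_r|$ from $x_r$, such that no point of $\Delta(\OO)$ is within $\delta_r^2$ of $x_r$. By density we may take $y_r$ to be a $\Qb$-point. Since $\Lambda$ is finite over $X'$, it lifts to an integral point $z_r$ of $\Lambda$.

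The class $z_r$ is de Rham, so its $p$-adic component is fixed by an open subgroup of Galois. The flat section through $z_r$ therefore has slope zero. Since $x_r$ is canonical, the value $z_r'$ of this section at $x_r$ lies in $F^0\E$.

Pass to the limit $\KK$ at scale $\delta_r$. The terms of degree $n$ in the Taylor series for $z'_r$ are at most $\delta_r^n/|n!|\le\delta_r^{n/2}$ in size. So the limit $z'$ is the parallel transport of the limit $z$. The valuation ring of $\KK$ has a coefficient field $\kappa\supseteq\Qb$, and $z,z'$ lie in the formal neighbourhood of one point $z_0\in\Lambda(\kappa)$.

By Lemma \ref{l:locus} ii) and the Lefschetz principle, the formal germ of $\Lambda$ at $z_0$ is the reduced intersection of $F^0\E$ with the formal leaf through $z_0$. So $z$ lies on this leaf, and hence so does $z'$. It follows that $z'\in\Lambda$, and that the limit of the $x_r$ lies on $\Delta$. Now (C) contradicts the choice of $y_r$.
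\end{proof}

\begin{proof}[Proof of Proposition \ref{p:count}]
Take $r$ as in Lemma \ref{l:cone}, and $c=c(r)$ as in Lemma \ref{l:arc}. Any set of more than $p^c$ canonical points then contains one with a lift within $|p|$ of $\Delta(\OO)$. By Lemma \ref{l:gap}, that point lies in $\pi(\Delta)$.
\end{proof}

\begin{remark}\label{r:end}
We require the connected monodromy group to be a torus for every $\ell$, because the prime $p$ depends on the point and we need semisimplicity there. A point which is toric for a single $\ell$ has toric semisimplification for all $\ell$. So the version for one fixed $\ell$ would follow from the semisimplicity conjecture, but we do not prove it. Likewise, passing to points defined by a commutative Mumford--Tate group would require a comparison between Hodge structures and Galois representations which is not known in general. Theorem \ref{t:zero} enters only through \eqref{e:split}; Propositions \ref{p:finite} and \ref{p:count} do not depend on it.
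\end{remark}

\end{document}
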